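\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}
\newtheorem{problem}[lemma]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
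\newcommand{\fq}{\mathfrak{q}}
\newcommand{\df}{=_{\textup{def}}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Short rational equivalences on products of very general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study zero-cycles on a product of two very general curves of large genera $g$ and $h$. We show that a rationally trivial zero-cycle supported on at most $cgh$ points is a sum of principal divisors on fibers of the two projections. Here $c>0$ is an absolute constant, and the order $gh$ is optimal. The main step is an interpolation theorem for holomorphic $2$-forms on the product.
\end{abstract}

\maketitle

\section*{Introduction}

Mumford \cite{Mum} showed that holomorphic $2$-forms obstruct rational equivalences among general points of a surface. Voisin \cite{Voi} took up the problem of finding \emph{all} rational equivalences of low degree when the surface is very general but the points are arbitrary. She proved that distinct points of a very general surface of degree at least $7$ in $\PP^3$ are never equivalent (see also \cite{CLS}). On a product of curves, exterior products of zero-cycles are known to be nonzero under transcendence hypotheses on the points \cite{RS,Ker}. We make no assumption on the points, and solve Voisin's problem for a product of very general curves in a range which is optimal up to a constant factor.

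Call the curves $X\times\{y\}$ the \textit{rows} of $X\times Y$, and the curves $\{x\}\times Y$ its \textit{columns}. A zero-cycle is \textit{fibral} if it is a sum of principal divisors on rows and columns. Zero-cycles modulo fibral ones form the group $\Pic(X)\otimes\Pic(Y)$. The question is therefore how many points are needed to write down a nonzero element in the kernel of
\[ \Pic(X)\otimes\Pic(Y)\ \longrightarrow\ \CH_0(X\times Y). \]
Our main result says that this number grows like the product of the genera.

\begin{Lthm}\label{thm:cycles}
There is a constant $c>0$ with the following property. Let $X$ and $Y$ be very general curves of genera $g,h\geq 1/c$, and let $z$ be a zero-cycle on $X\times Y$ supported on at most $cgh$ points. If $z$ is rationally equivalent to zero, then
\begin{enumerate}
\item[(i)] the support of $z$ lies in a union of at most $g/10$ columns and $h/10$ rows;
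\item[(ii)] $z$ is fibral.
\end{enumerate}
\end{Lthm}

\noindent The coefficients of $z$ are unrestricted. The theorem is false with $20gh$ in place of $cgh$ (see Example~\ref{ex:sharp}), but we do not determine the best constant.

Points of a product can be separated one row and one column at a time by decomposable $2$-forms, as in the work of Chen and Martin \cite{CM} on degrees of irrationality. For points with distinct coordinates this works only in a range which is linear in the genera. To reach the quadratic range we prove the following statement about the full canonical system.

\begin{Lthm}\label{thm:interp}
There is a constant $\varepsilon>0$ with the following property. Let $X$ and $Y$ be general curves of genera $g,h\geq2$, and put $a=\lfloor\varepsilon h\rfloor$ and $b=\lfloor\varepsilon g\rfloor$. Let $\Gamma\subseteq X\times Y$ be a set of at most $ab$ points, with at most $b$ in each row and at most $a$ in each column. Then $\Gamma$ imposes independent conditions on the sections of
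\[ K_X(-D)\boxtimes K_Y(-E) \]
for all effective divisors $D$ and $E$ with $\deg D\leq b$ and $\deg E\leq a$.
\end{Lthm}

\noindent It is essential that the \emph{pair} $(X,Y)$ be general, since any $3g-2$ points on the diagonal of $X\times X$ impose dependent conditions on $2$-forms.

\begin{remark}
Lazarsfeld and Martin \cite{LM} conjectured that a curve $Z$ dominating two very general curves has gonality at least a constant multiple of $gh$. This follows from Theorem~\ref{thm:cycles} applied to equivalences carried by a single curve. We may assume that $g$ and $h$ are large and that $Z$ maps birationally into $X\times Y$. A general fiber $F$ of a map $Z\to\PP^1$ is evenly distributed among at least $\gon(X)>g/2$ columns, and among at least $\gon(Y)>h/2$ rows. So $g/10$ columns and $h/10$ rows cannot cover $F$. Applying (i) to the difference of two fibers gives $2\deg F>cgh$.
\end{remark}

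\subsection*{Outline} In \S1 we discuss first-order deformations of zero-cycles and introduce the two kinds of curves used to prove Theorem~\ref{thm:interp}: hyperbolic surfaces with a spectral gap, and complete intersections in abelian threefolds. Both theorems are proved in \S2, and \S3 lists some questions. We work over $\C$. A pair of curves is very general if it lies in no proper subvariety of $M_g\times M_h$ defined over $\overline{\Q}$.

\section{Background}

We will often use that an effective divisor of degree less than $\gon(X)$ imposes independent conditions on $H^0(K_X)$, and that a curve dominating $X$ has gonality at least $\gon(X)$.

\subsection{Zero-cycles and their first-order deformations}

We begin by showing that the range in Theorem~\ref{thm:cycles} has the right order.

\begin{example}[An equivalence which is not fibral]\label{ex:sharp}
Let $Z\subseteq X\times Y$ be a smooth divisor in the exterior product of line bundles of degrees $2g+1$ and $2h+1$. Its genus is $\gamma=8gh+g+h$. Fix $o=(x_o,y_o)\in Z$ and take $\gamma+1$ very general points $(x_i,y_i)\in Z$. Their sum is linearly equivalent to an effective divisor $\sum(x_j',y_j')$ containing $o$. The classes $x_o,x_1,\ldots,x_{\gamma+1}$ are independent in $\Pic(X)_\Q$, and the $y_i$ are independent in $\Pic(Y)_\Q$. An equality $\sum x_i\otimes y_i=\sum x_j'\otimes y_j'$ would give two minimal decompositions of a tensor of rank $\gamma+1$, and would put $x_o$ in the span of the $x_i$. So we obtain a rationally trivial cycle on at most $2\gamma+2\leq 20gh$ points which is not fibral.
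\end{example}

Let $\mathcal X\to S$ be a smooth family of curves of genus at least $2$ over a smooth variety. Let $X$ be the fiber over $s$ and let $\rho_X\colon T_sS\to H^1(T_X)$ be the Kodaira--Spencer map. For $\xi\in T_sS$, the cotangent bundle of the corresponding first-order deformation restricts to an extension
\[ 0\longrightarrow\OO_X\longrightarrow\Omega_\xi\longrightarrow K_X\longrightarrow0 \]
with class $\rho_X(\xi)$. We write $\tilde\alpha$ for a section of $\Omega_\xi$ and $\alpha$ for its image in $H^0(K_X)$. For a section $x$ of the family put $x(\tilde\alpha)\df\tilde\alpha(x_*\xi)$. If $\rho_X(\xi)=0$ then the deformation is canonically trivial and $x$ has a velocity $\xi x$, so that $\alpha(\xi x)$ is defined. Both notations extend linearly to combinations of sections.

We say that $\xi$ is \textit{Schiffer at $p\in X$} if $\rho_X(\xi)$ spans the kernel of $H^1(T_X)\to H^1(T_X(p))$. If $\rho_X$ is surjective, the Schiffer vectors at general points span $T_sS$. When $\xi$ is Schiffer at $p$, the inclusion $K_X(-p)\subseteq K_X$ lifts to a map $\sigma\colon K_X(-p)\to\Omega_\xi$. This map does not vanish at $p$, because the extension does not split. Hence:
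\begin{equation}\label{eq:schiffer}
\parbox{0.85\textwidth}{$x(\sigma\alpha)$ is a multiple of the value of $\alpha$ at $x(s)$, as a section of $K_X(-p)$, and the multiple is nonzero if $x(s)=p$.}
\end{equation}

The next lemma is Mumford's trace argument, in the infinitesimal form used in \cite{Voi}.

\begin{lemma}\label{lem:trace}
Let $(X,Y)$ be very general and let $\sum n_i(x_i,y_i)$ be rationally trivial. Then $X$, $Y$, the points $x_i,y_i$, and any finitely many further points extend to families with sections over a smooth variety $S$, in such a way that for every $s\in S$:
\begin{enumerate}
\item $(\rho_X,\rho_Y)$ is surjective, both fibers have maximal gonality, and distinct sections take distinct values;
\item for all $\xi\in\ker\rho_Y$, $\xi'\in\ker\rho_X$, $\tilde\alpha\in H^0(X_s,\Omega_\xi)$ and $\tilde\beta\in H^0(Y_s,\Omega_{\xi'})$,
\begin{equation}\label{eq:trace}
\sum_i n_i\Big(x_i(\tilde\alpha)\,y_i(\tilde\beta)-\alpha(\xi'x_i)\,\beta(\xi y_i)\Big)=0.
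\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Spread out all the data over $\overline\Q$, including the curves $C\to X\times Y$ and the functions $C\to\PP^1$ which realize the rational equivalence. After shrinking $S$ we have (1), and each function extends to a finite map $\mathcal C\to\PP^1\times S$ from a smooth family, whose zeros and poles are sections.

Pull back to a surface germ with tangent vectors $\xi,\xi'$. Using the trivializations in the directions $\xi'$ and $\xi$ respectively, $\tilde\alpha$ and $\tilde\beta$ define $1$-forms on the total space along the fiber $X_s\times Y_s$. The left side of \eqref{eq:trace} is $\sum n_i(x_i,y_i)^*(\tilde\alpha\wedge\tilde\beta)$ evaluated on $(\xi,\xi')$. Pull this $2$-form back to $\mathcal C$ and take its trace. The result is a section of $\OO_{\PP^1}\oplus K_{\PP^1}^{\oplus2}$, so it takes the same value at $0$ and $\infty$. These values are the sums over the zeros and over the poles of the function.
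\end{proof}

We also need to pass from first-order relations on one curve to linear equivalences. For this we use Griffiths' infinitesimal invariant \cite{Gri} and Green's method of flat lifts \cite{Gre}.

\begin{lemma}\label{lem:one}
Suppose that $S$ is connected and $\rho_X$ is everywhere surjective. Let $x_1,\ldots,x_r$ be disjoint sections, where $1\leq r\leq\gon(X_s)-3$ for all $s$, and let $A$ be an integral combination of sections. Assume that for each $s$ there are $c_1,\ldots,c_r\in\C$ such that
\[ A(\tilde\alpha)=\sum c_l\,x_l(\tilde\alpha)\qquad\text{for all }\xi\in T_sS\text{ and }\tilde\alpha\in H^0(\Omega_\xi). \]
Then $A$ lies in the span of the $x_l$ in $\Pic(X_s)_\Q$ for every $s$.
\end{lemma}

\begin{proof}
Put $D=\sum x_l$. Taking $\tilde\alpha=1\in H^0(\OO_X)$ gives $\deg A=\sum c_l$. Taking $\xi$ Schiffer at $x_l$ and $\alpha\in H^0(K(-D))$ with a simple zero at $x_l$ gives $c_l=A(\sigma\alpha)/x_l(\sigma\alpha)$, so $c_l$ is holomorphic in $s$.

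Let $\mathcal H\supseteq\mathcal F$ be the bundles with fibers $H^1(X_s,\C)\supseteq H^0(K)$, and let $\nabla$ be the Gauss--Manin connection. Locally on $S$, lift the normal functions of $A-(\deg A)x_1$ and of $x_l-x_1$, for $l\geq2$, to sections $\nu$ and $\nu_l$ of $\mathcal H$. Differentiating the abelian integrals gives Griffiths' formula $\langle\nabla_\xi\nu_l,\alpha\rangle=(x_l-x_1)(\tilde\alpha)$ for $\tilde\alpha\in H^0(\Omega_\xi)$, and similarly for $\nu$. Consider
\[ \vartheta\ \df\ \nabla\nu-\sum_{l\geq2}c_l\nabla\nu_l. \]
By hypothesis $\langle\vartheta(\xi),\alpha\rangle=0$ whenever $\alpha$ lifts to $\Omega_\xi$. So $\vartheta$ modulo $\mathcal F$ vanishes on $\ker\rho_X$, and defines a linear map $H^0(K)\to H^0(2K)$ whose value at $\alpha$ vanishes wherever $\alpha$ does. Such a map is multiplication by a holomorphic $1$-form. After changing $\nu$ by a section of $\mathcal F$, we may therefore assume that $\vartheta$ takes values in $\mathcal F$.

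Reducing $\nabla\vartheta=-\sum dc_l\wedge\nabla\nu_l$ modulo $\mathcal F$ gives, for all $\xi_1,\xi_2$ and $\alpha$,
\[ \langle\rho_X(\xi_1),\vartheta(\xi_2)\alpha\rangle-\langle\rho_X(\xi_2),\vartheta(\xi_1)\alpha\rangle
=\pm\sum_{l\geq2}\big(dc_l(\xi_1)\langle\nabla_{\xi_2}\nu_l,\alpha\rangle-dc_l(\xi_2)\langle\nabla_{\xi_1}\nu_l,\alpha\rangle\big). \]
Take $\xi_1$ Schiffer at a general point $p$, $\xi_2$ Schiffer at $x_l$, and $\alpha\in H^0(K(-D-p))$ with a simple zero at $x_l$. By \eqref{eq:schiffer} we get $dc_l(\xi_1)=0$, so the $c_l$ are constant. Now take $\xi_1,\xi_2$ Schiffer at general points $p_1,p_2$. Evaluations at $p_1$ and $p_2$ are independent on $H^0(K)$, so $\vartheta(\xi_2)$ vanishes at $p_1$. Hence $\vartheta=0$.

Thus $\nu-\sum c_l\nu_l$ is congruent modulo $\mathcal F$ to a flat section. This section is unique, as $\mathcal F$ has no nonzero flat local sections. It follows that the classes of the normal functions satisfy $[\nu]=\sum c_l[\nu_l]$ in $H^1(S,H^1(X_s,\C))$, and so they satisfy a relation of the same form with rational coefficients. Clearing denominators, we get a section of the relative Jacobian with trivial integral class. It is the exponential of a global section of the Lie algebra, so it is infinitely divisible in the Mordell--Weil group. The family has no fixed part, so this group is finitely generated by the Lang--N\'eron theorem, and the section is zero.
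\end{proof}

\subsection{Tools used in the proof of Theorem~\ref{thm:interp}}

Our first tool bounds sections of vector bundles of every rank. Arezzo, Ghigi, and Loi \cite[Theorem 1.1]{AGL} prove the following. Let $\cE$ be a globally generated bundle of rank $r$ on a curve $X$, with $N=h^0(\cE)>r$, whose Gieseker point $\bigwedge^rH^0(\cE)\to H^0(\det\cE)$ is stable under $\mathrm{SL}(H^0(\cE))$. Then the first eigenvalue of any conformal metric satisfies
\begin{equation}\label{eq:AGL}
\lambda_1(X)\cdot\operatorname{area}(X)\ \leq\ \frac{4\pi N}{N-r}\cdot\frac{\deg\cE}{r}.
\end{equation}
By Mirzakhani \cite[Theorem 4.8]{Mir} and Cheeger's inequality, for all large $g$ the hyperbolic surfaces with $\lambda_1\geq1/500$ form a set of positive measure in $M_g$.

\begin{lemma}\label{lem:cliff}
Suppose that the hyperbolic metric of $X$ has $\lambda_1\geq1/500$, and put $\kappa=(g-1)/500$. If all subsheaves of a bundle $\cE$ have slope at most $\mu$, where $0\leq\mu<\kappa$, then
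\[ h^0(\cE)\ \leq\ \frac{\rk\cE}{1-\mu/\kappa}. \]
In particular $\gon(X)\geq\kappa/2$.
\end{lemma}

\begin{proof}
Replace $\cE$ by a subsheaf which maximizes $h^0/\rk$ and has minimal rank with this property. We may assume that it is globally generated and that $N>r$. A subspace of $H^0(\cE)$ of dimension $0<j<N$ then generates a subsheaf of rank greater than $jr/N$. Given a basis with weights $w_1\leq\cdots\leq w_N$ of sum zero, not all zero, choose $r$ generically independent basis vectors greedily. More than $jr/N$ of them are among the first $j$, so their total weight is negative. By the Hilbert--Mumford criterion the Gieseker point is stable, and \eqref{eq:AGL} gives $1-r/N\leq\mu/\kappa$.
\end{proof}

Our second tool is a curve of large gonality whose canonical series contains many products. Let $(M,L_0)$ be a very general polarized abelian threefold of type $(1,1,d)$. Its Hodge classes are spanned by the powers of $L_0$ \cite{Mat}, and $L_0$ and $L_0^2/2$ are indivisible integral classes. So every divisor is numerically a multiple of $L_0$, and every curve has $L_0$-degree at least $3d$.

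\begin{lemma}\label{lem:koszul}
Let $N$ be ample on $M$, and let $J\subseteq H^0(N)$ have base ideal $\fc$ of finite colength. Let $\fq$ be an ideal of finite colength with $H^i(mN\otimes\fq)=0$ for all $i,m\geq1$. Then
\[ H^1(4N\otimes\fc\fq)=0\qquad\text{and}\qquad J\cdot H^0(7N\otimes\fq)=H^0(8N\otimes\fc\fq). \]
\end{lemma}

\begin{proof}
The Koszul complex with terms $\bigwedge^iJ\otimes\fq(-iN)$ surjects onto $\fc\fq$ and is exact off a finite set. Both claims follow from \cite[Proposition B.1.2]{Laz}.
\end{proof}

The estimate for curves in the next proof is in the spirit of Chardin and Philippon \cite{CP}.

\begin{lemma}\label{lem:L}
Every subscheme of $M$ of length less than $d$ imposes independent conditions on $L\df48L_0$. Consequently, a subspace of $H^0(L)$ of codimension $e\leq d-2$ has a finite base scheme of length at most $e$.
\end{lemma}

\begin{proof}
Let $H=3L_0$, which is very ample. We claim that the restriction of $H^0(4H)$ to any curve $C$ has rank at least $d$. This is clear if it holds for $H$. Otherwise more than $26d$ independent sections of $H$ vanish on $C$. They have no fixed divisor, since $h^0(2L_0)=8d$. Two general ones, together with a general section of $H$, cut out a finite scheme containing $H\cdot C\geq 9d$ points of $C$. The claim now follows from Lemma~\ref{lem:koszul}.

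By the claim, the sections of $4H$ vanishing on a scheme of length less than $d$ have finite base locus. Apply Lemma~\ref{lem:koszul} with $N=4H$.
\end{proof}

Put $U=H^0(L)$ and $n=\dim U=48^3d$. A complete intersection of two divisors in $|4L|$ has arithmetic genus $384n+1$. Given a large $h$, take the least $d$ for which $\delta\df384n+1-h\geq0$. Then $\delta$ is bounded by an absolute constant. By Lemma~\ref{lem:L} and Bertini's theorem, a smooth surface in $|4L|$ contains an irreducible complete intersection $\overline Y$ with $\delta$ nodes and no other singularities. Its normalization $Y_0$ has genus $h$, and $K_{Y_0}=8L-\Delta$, where $\Delta$ is the preimage of the nodes.

For an effective divisor $G$ on $Y_0$, let $\fq_G\subseteq\OO_M$ be the ideal of functions whose pullback vanishes on $\Delta+G$. It has colength $\delta+\deg G$ and surjects onto $\OO_{Y_0}(-\Delta-G)$. Define
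\[ \overline W_G\ \df\ \text{image of }H^0(M,8L\otimes\fq_G)\text{ in }H^0(K_{Y_0}(-G)). \]
By Lemma~\ref{lem:L}, divisors of degree less than $d-\delta$ impose independent conditions on $\overline W_0$. Hence $\gon(Y_0)>d/2$ when $h$ is large.

\section{Proofs of Theorems \ref{thm:cycles} and \ref{thm:interp}}

\subsection{Proof of Theorem~\ref{thm:cycles}}

We assume Theorem~\ref{thm:interp}, with $\varepsilon\leq1/10$. Choose $c$ so small that $g,h\geq1/c$ implies $a,b\geq2$ and $cgh\leq(a-1)(b-1)$. Let $D$ be the sum of the points of $X$ whose column contains more than $a$ points of the support of $z$. Let $E$ be the sum of the points of $Y$ whose row contains more than $b$. Then $\deg D<b-1$ and $\deg E<a-1$.

Let $\Gamma$ be the part of the support outside these rows and columns, and suppose that $(x,y)\in\Gamma$. Apply \eqref{eq:trace} to $\sigma\alpha$ and $\sigma\beta$, where $\xi$ is Schiffer at $x$, $\xi'$ is Schiffer at $y$, and
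\[ \alpha\in H^0(K_X(-D-x)),\qquad\beta\in H^0(K_Y(-E-y)). \]
By \eqref{eq:schiffer} we get a linear relation among the values of $\alpha\boxtimes\beta$ on $\Gamma$, with a nonzero coefficient at $(x,y)$. This contradicts Theorem~\ref{thm:interp}. So $\Gamma$ is empty, which proves (i).

If $D$ or $E$ is zero, replace it by an arbitrary point. Changing notation, write $D=\sum x_l$, $E=\sum y_j$, and
\[ z=\sum_jA_j\times y_j+\sum_lx_l\times B_l. \]
Spread these data out as in Lemma~\ref{lem:trace}, and fix any $s\in S$.

\begin{lemma}\label{lem:cross}
For each $l$, either $\xi'x_l=0$ for all $\xi'\in\ker\rho_X$, or $\beta(\xi B_l)=0$ for all $\xi\in\ker\rho_Y$ and $\beta\in H^0(K_Y(-E))$.
\end{lemma}

\begin{proof}
Let $\xi'$ be Schiffer at a general point $q$ and let $\beta\in H^0(K_Y(-E-q))$. The rows do not contribute to \eqref{eq:trace}. Let $\xi$ be Schiffer at $p$, where either $p=x_l$ or $p\notin D$. Choose a section $\alpha$ of $K_X(-p)$ which vanishes at every point of $D$ except $x_l$. Then
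\[ x_l(\sigma\alpha)\,B_l(\sigma\beta)=\alpha(\xi'x_l)\,\beta(\xi B_l). \]
The case $p=x_l$ gives $B_l(\sigma\beta)=0$. The case $p\notin D$ then gives $\beta(\xi B_l)\cdot\xi'x_l=0$.

If the second alternative fails, then for some Schiffer vector $\xi$ at a point $p\notin D$ the functional $\beta\mapsto\beta(\xi B_l)$ is nonzero on $H^0(K_Y(-E))$. It remains nonzero on $H^0(K_Y(-E-q))$ for general $q$. So $\xi'x_l=0$ for a spanning set of vectors $\xi'$.
\end{proof}

Now take $\xi'$ Schiffer at $y_j$, and $\beta\in H^0(K_Y(-E))$ with a simple zero at $y_j$. By Lemma~\ref{lem:cross}, equation \eqref{eq:trace} becomes
\[ y_j(\sigma\beta)\,A_j(\tilde\alpha)+\sum_lB_l(\sigma\beta)\,x_l(\tilde\alpha)=0 \]
for all $\xi\in\ker\rho_Y$ and all $\tilde\alpha$, and $y_j(\sigma\beta)\neq0$. Apply Lemma~\ref{lem:one} to the subfamily through our original pair on which $Y$ is constant. It shows that $A_j$ lies in the span of the $x_l$ in $\Pic(X)_\Q$. By symmetry, $B_l$ lies in the span of the $y_j$.

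A nonzero multiple of $z$ thus differs by a fibral cycle from a cycle $z'$ supported on $D\times E$. The cycle $z'$ is rationally trivial and has fewer than $b$ points in each row and fewer than $a$ in each column. The proof of (i) gives $z'=0$. So $z$ is torsion in
\[ \Pic(X)\otimes\Pic(Y)\ \cong\ \mathbb Z\oplus JX\oplus JY\oplus(JX\otimes JY). \]
Its first three components vanish because $z$ is rationally trivial. The last summand is a tensor product of divisible groups, hence torsion-free. This proves (ii).

\subsection{Proof of Theorem~\ref{thm:interp}}

We may assume that $a,b\geq1$, so that $g,h\geq1/\varepsilon$. Keep the notation of \S1.2. The numbers $h$, $d$, and $n$ are comparable up to absolute constants, as are $g$ and $\kappa$. We can therefore fix $\varepsilon$ so small that the constructions of \S1.2 apply and
\begin{equation}\label{eq:constants}
\theta\ \df\ 5b/\kappa\ <\ 1/2,\qquad 9a+4\theta n\ \leq\ d/2.
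\end{equation}

The pairs for which the theorem fails form a constructible set, and we suppose for contradiction that it is dense. By Mirzakhani's theorem we can choose $X$ such that $\lambda_1(X)\geq1/500$, $\Hom(JX,JY_0)=0$, and the theorem fails for $(X,Y)$ with $Y$ general. Note that $\gon(X)>5b$.

Put $R=\C[[t]]$ and $K=\C((t))$. After a finite base change, we obtain a smooth family $\mathcal Y/R$ with special fiber $Y_0$, relative divisors $D\subseteq X_R$ and $E\subseteq\mathcal Y$, and $R$-points $(x_i,y_i)$ for $1\leq i\leq k\leq ab$, which form a counterexample over $K$.

We first prove a statement on the special fiber.

\begin{lemma}\label{lem:special}
Let $\zeta\subseteq X\times Y_0$ be a subscheme of length at most $ab$. Let $P_0$ and $Q_0$ be effective divisors on $X$ and $Y_0$ with $\deg P_0\leq4b$ and $\deg Q_0\leq5a$. Then there is a divisor $G\geq Q_0$ of degree at most $d/2$ such that the image of
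\[ H^0(K_X(-P_0))\otimes\overline W_{Q_0}\ \longrightarrow\ \big(K_X(-P_0)\boxtimes K_{Y_0}(-Q_0)\big)\big|_\zeta \]
contains $\alpha\boxtimes\beta$ for every local section $\alpha$ of $K_X(-P_0)$ and every $\beta\in\overline W_G$.
\end{lemma}

\begin{proof}
Let $\cE$ be the dual of the kernel of $U\otimes\OO_X\to(\mathrm{pr}_X)_*(L|_\zeta)$. It is generically globally generated, of rank $n$ and degree at most $ab$. So the step $\cE'$ of its Harder--Narasimhan filtration consisting of the slopes greater than $b$ has rank at most $a$.

For general $x,x'\in X$, choose a section $\eta$ of $K_X(-P_0+x+x')$ with poles at $x$ and $x'$. Let $J\subseteq U$ consist of those $u$ for which $(\eta\boxtimes u)|_\zeta$ lies in the image of $H^0(K_X(-P_0))\otimes U$. By Serre duality the codimension of $J$ is
\[ e=h^0(\cE(P_0))-n-h^0(\cE(P_0-x-x')). \]
Lemma~\ref{lem:cliff} gives
\[ e\ \leq\ 2\rk\cE'+h^0\big((\cE/\cE')(P_0)\big)-n\ \leq\ 2a+2\theta n. \]
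By Lemma~\ref{lem:L} the base ideal $\fc$ of $J$ has colength at most $e$. Write $\fc\OO_{Y_0}=\OO_{Y_0}(-G')$ and $G=Q_0+G'$. Since $\overline Y$ is nodal we have $\deg G'\leq2e$, so $\deg G\leq d/2$ by \eqref{eq:constants}.

As $(x,x')$ varies, $G'$ defines a rational map from $X\times X$ to a symmetric power of $Y_0$. Its linear equivalence class is constant because $\Hom(JX,JY_0)=0$. Since $\deg G'<\gon(Y_0)$, the divisor $G'$ is itself constant.

We have $\fq_G=\fc\fq_{Q_0}+\mathcal I_{\overline Y}$, and $\overline Y$ is cut out by sections of $4L$. By Lemma~\ref{lem:koszul}, $H^0(4L)$ surjects onto $\OO_M/\fc\fq_{Q_0}$. So every section of $8L\otimes\fq_G$ agrees on $\overline Y$ with an element of
\[ H^0(8L\otimes\fc\fq_{Q_0})=J\cdot H^0(7L\otimes\fq_{Q_0}). \]
By the definition of $J$, the image in the statement therefore contains $\eta\boxtimes\overline W_G$. As $x$ and $x'$ range over general points $p_1,\ldots,p_m$, the forms $\eta$ and $H^0(K_X(-P_0))$ together span $H^0(K_X(-P_0+\sum p_i))$. For large $m$ this space surjects onto any given finite subscheme of $X$.
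\end{proof}

The difficulty in applying Lemma~\ref{lem:special} is that many of our points may specialize into a single row or column. The evaluation map is then not surjective modulo $t$. We will correct this by twisting with suitable ideals on the two factors.

Let $\cA$ be the product of the completed local rings of $X_R$ at the specializations of the $x_i$, and define $\cB$ similarly on $\mathcal Y$. Trivialize $\omega_{X_R/R}(-D)$ and $\omega_{\mathcal Y/R}(-E)$ at these points. For a relative divisor $P\geq D$ put $V_P=H^0(\omega_{X_R/R}(-P))$, and let $\cA_P\subseteq\cA$ be the principal ideal defined by $P-D$. Thus $V_P$ maps to $\cA_P$. Define $W_Q$ and $\cB_Q$ in the same way for $Q\geq E$. Let $W_Q^\circ\subseteq W_Q$ consist of the sections whose reduction lies in $\overline W_{Q_0}$, where $Q_0$ is the special fiber of $Q$.

If $\deg P<\gon(X)$, then $V_P$ surjects onto $H^0(K_X(-P_0))$ and $V_D$ surjects onto $\cA/\cA_P$. So if $\fa\supseteq\cA_P$ is an ideal and $V(\fa)$ denotes its preimage in $V_D$, then
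\begin{equation}\label{eq:split}
\fa=V(\fa)+\cA_P.
\end{equation}
The same statements hold on $\mathcal Y$ when $\deg Q\leq d/2$. For subsets $F\subseteq\cA$ and $F'\subseteq\cB$, we write $F\cdot F'$ for the submodule of $R^k$ spanned by the vectors $(f(x_i)f'(y_i))_i$.

Each factor $(\Lambda,\fm)$ of $\cA$ or $\cB$ is a regular local ring of dimension two. Given a nonzero ideal $\fj\subseteq\Lambda$, choose a composition of point blow-ups $\cZ\to\Spec\Lambda$ on which $\cN=\fj\OO_\cZ$ is invertible, and put
\[ \fj_m\ \df\ H^0(\cZ,\cN^m)\ \supseteq\ \fj^m. \]
The reduced closed fiber $T\subseteq\cZ$ is a point or a union of rational curves. We have $H^1(\OO_\cZ)=0$, and hence $H^1(\cN)=0$ because $\cN$ is globally generated.

\begin{lemma}[Rows]\label{lem:rows}
There are a divisor $Q\geq E$ of degree at most $5a$ and an ideal $\fb\supseteq\cB_Q$ such that $V_P\cdot\fb=\cA_P\cdot\fb$ for all $P\geq D$ of degree at most $4b$.
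\end{lemma}

\begin{proof}
Choose $y\in\cB$ which in each factor is a local coordinate plus a constant, with distinct constants. Evaluation at the points $(x_i,y_i)$ gives a map from $K[y]_{<a}\otimes\OO_{X_K}$ to a sheaf of length $k$. Its kernel has slope at least $-b$, so it contains a semistable bundle of slope at least $-b$. By Langton's theorem \cite{Lan}, this bundle extends to a bundle $\cE$ on $X_R$ with semistable special fiber $\cE_0$.

Let $e_1,\ldots,e_r$ be a basis of $H^0(\cE^\vee)$. Their reductions are linearly independent. After scaling, the inclusion of $\cE_K$ has the form $f=\sum q_j(y)e_j$, where $q_j\in R[y]_{<a}$ and $q_1\not\equiv0\bmod t$. In each factor $\Lambda$ of $\cB$ let $\fj=(q_1,\ldots,q_r)$, and define $\fb$ by $\fb\Lambda=\fj_2^2$. Since $q_1^4\in\fb$, we may take $Q=E+4\operatorname{div}(q_1)$. From now on we work in one factor.

The map $f$ induces $\cE_0\to\cN$ on $X\times T$. For each $\tau\in T$, the resulting map $\cE_0\to\OO_X$ is nonzero, because the $q_j$ generate $\cN$. By semistability it vanishes at no more than $b$ points. A component of the zero locus dominating $X$ would thus have gonality at most $b$, which is impossible. So for general $x\in X$, two general elements $f_1,f_2$ of $f(\cE_x)$ generate $\cN$ along $T$, and hence on $\cZ$. Their Koszul complex gives $\fj_2=f_1\fj_1+f_2\fj_1$.

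Put $F=\fj_2/\fm\fj_2$ and $\cG=(\cA\cdot\fj_2)/(\cA\cdot\fm\fj_2)$, and let $\cK$ be the kernel of the surjection $F\otimes\OO_X\to\cG$. We have shown that $f$ induces a generically surjective map
\[ \cE_0\otimes(\fj_1/\fm\fj_1)\longrightarrow F\otimes\OO_X. \]
Its image lies in $\cK$, since $f$ vanishes at all the points $(x_i,y_i)$. Hence every quotient bundle of $\cK$ has slope at least $-b$.

Let $V'\subseteq\cA$ be obtained by dividing $V_P$ by a generator of $\cA_P$. It suffices to show that $V'\cdot\fj_2^2=\cA\cdot\fj_2^2$. If not, Nakayama's lemma gives a nonzero functional $\lambda$ on $(\cA\cdot\fj_2^2)/(\cA\cdot\fm\fj_2^2)$ which kills $V'\cdot\fj_2^2$. Each $u\in F$ defines a functional $\lambda(u\,\cdot\,)$ on $\cG$. Let $F'\subseteq F$ be the subspace on which this functional is zero, and let $m>0$ be its codimension. Since multiplication is commutative, all these functionals vanish on the subsheaf $\cG'\subseteq\cG$ generated by $F'$. So the cokernel of
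\[ (F/F')\otimes H^0(K_X(-P_0))\longrightarrow\cG/\cG' \]
has dimension at least $m$. The kernel $\overline{\cK}$ of $(F/F')\otimes\OO_X\to\cG/\cG'$ is a quotient of $\cK$ of rank $m$, and Serre duality gives $h^0(\overline{\cK}{}^\vee(P_0))\geq2m$. But subsheaves of $\overline{\cK}{}^\vee(P_0)$ have slope at most $5b<\kappa/2$. This contradicts Lemma~\ref{lem:cliff}.
\end{proof}

For the columns we use the abelian threefold in place of the spectral gap.

\begin{lemma}[Columns]\label{lem:columns}
There are a divisor $P\geq D$ of degree at most $4b$ and an ideal $\fa\supseteq\cA_P$ of finite colength such that $\fa\cdot W_Q^\circ=\fa\cdot\cB_Q$ for all $Q\geq E$ of degree at most $d/2$.
\end{lemma}

\begin{proof}
Trivialize $L$ at the specializations of the $y_i$, and lift $U\to\cB/t\cB$ to a linear map $U\to\cB$. Fix a factor $\Lambda$ of $\cA$, to which $k_\Lambda$ of the points specialize, and put $\cM=\Lambda\cdot U$. For ideals $\fj\subseteq\Lambda$ of finite colength consider
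\[ \psi(\fj)\ \df\ \length(\cM/\fj\cM)-a\cdot\length(\Lambda/\fj). \]
This function is bounded above. Indeed, let $v_1,\ldots,v_r$ be the orders of $\fj$ along the distinct sections $x_i$. The image of $\Lambda\to R^r$ has finite colength, so $\length(\Lambda/\fj)\geq\sum v_j-O(1)$. Up to finite colength, $\cM$ is the direct sum of its parts supported on the $r$ columns, each of rank at most $a$. So $\length(\cM/\fj\cM)\leq a\sum v_j+O(1)$.

Choose $\fj$ maximizing $\psi$, and define $\fa$ by $\fa\Lambda=\fj_3$. The ideal $\fj^+=(\fj:t)$ satisfies
\[ \length(\fj^+/\fj)=\length\Lambda/(\fj,t)\qquad\text{and}\qquad\length(\fj^+\cM/\fj\cM)\leq k_\Lambda. \]
Since $\psi(\fj^+)\leq\psi(\fj)$, some element of $\fj$ has order at most $k_\Lambda/a$ modulo $t$. The cubes of these elements define $P-D$, which has degree at most $3k/a\leq3b$.

Let $I\subseteq\fj\otimes_\C U$ be the kernel of the map to $\fj\cM/\fm\fj\cM$. A point $\tau\in T$ determines an ideal $\fj'\subseteq\fj$ with $\fj/\fj'\cong\C$. The image $I_\tau$ of $I$ in $(\fj/\fj')\otimes U\cong U$ has codimension $\length(\fj\cM/\fj'\cM)$, which is at most $a$ by maximality. By Lemma~\ref{lem:L}, the base locus of $I$ in $T\times M$ has at most $a$ points over each $\tau$. Its projection $\Sigma\subseteq M$ therefore has dimension at most one. Moreover $\Sigma$ does not contain $\overline Y$, because $\gon(Y_0)>a$.

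Let $M'$ be a general member of the pencil in $|4L|$ defining $\overline Y$. It is smooth and meets $\Sigma$ in a finite set. A general $u\in U$ cuts out a smooth curve $C\subseteq M'$ which avoids $\Sigma$, the specializations of the $y_i$, and the zeros of $\fq\df\fq_{Q_0}\OO_{M'}$. Three general elements $f_1,f_2,f_3\in I$ then generate $\cN\boxtimes L$ along $T\times C$, and hence on $\cZ\times C$. Since $K_C=5L$ and $H^1(\OO_\cZ)=H^1(\cN)=0$, their Koszul complex shows that
\[ \fj_3\otimes H^0(C,mL)=\sum_i f_i\cdot\big(\fj_2\otimes H^0(C,(m-1)L)\big)\qquad\text{for }m\geq9. \]
As $K_{M'}=4L$, Kodaira vanishing and Lemma~\ref{lem:L} give $H^1(M',(m-2)L\otimes\fq)=0$. So sections of $(m-1)L$ on $C$ lift to $H^0(M',(m-1)L\otimes\fq)$, and
\begin{equation}\label{eq:descend}
\fj_3\otimes H^0(M',mL\otimes\fq)=\Big(u\,\fj_3+\sum_if_i\,\fj_2\Big)\cdot H^0(M',(m-1)L\otimes\fq).
\end{equation}

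Restricting to $Y_0$ and dividing by $u^{m-8}$ maps the left side of \eqref{eq:descend} to the finite-dimensional space $(\fj_3\cdot\cB_Q)/(\fm\fj_3\cdot\cB_Q)$. The terms involving the $f_i$ map to zero, so the image is the same for all $m\geq8$. The map is surjective for large $m$, hence for $m=8$. Nakayama's lemma finishes the proof.
\end{proof}

We can now combine the three lemmas. Take $(\fb,Q)$ from Lemma~\ref{lem:rows} and $(\fa,P)$ from Lemma~\ref{lem:columns}, and put
\[ N\ \df\ V(\fa)\cdot W(\fb)+t\,\fa\cdot\fb. \]
The ring $\cA\cdot\cB$ is free of rank $k$ over $R$, and its reduction defines a subscheme $\zeta\subseteq X\times Y_0$ of length $k$. Lift the divisor $G$ of Lemma~\ref{lem:special} to a relative divisor $Q'\geq Q$. That lemma gives
\[ \cA_P\cdot W_{Q'}^\circ\ \subseteq\ V_P\cdot W_Q+t\,\cA_P\cdot\cB_Q\ \subseteq\ N. \]
By \eqref{eq:split} it follows that $\fa\cdot W^\circ_{Q'}\subseteq N$, so $\fa\cdot\cB_{Q'}\subseteq N$ by Lemma~\ref{lem:columns}. Since $\fb=W(\fb)+\cB_{Q'}$, we get $V(\fa)\cdot\fb\subseteq N$. Lemma~\ref{lem:rows} now gives $\cA_P\cdot\fb=V_P\cdot\fb\subseteq N$. Using \eqref{eq:split} once more we find $\fa\cdot\fb=N$, and Nakayama's lemma yields
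\[ V(\fa)\cdot W(\fb)=\fa\cdot\fb. \]

After tensoring with $K$, the right side contains the $i$-th coordinate vector whenever $y_i\notin Q-E$. So any linear relation among the values of $V_D\otimes W_E$ at our points involves only the rows over $Q-E$. These rows are separated by $W_E$, because $\deg Q<\gon(Y_0)$. The points of each row are separated by $V_D$, because $\deg D+b<\gon(X)$. The relation is therefore trivial, a contradiction. This proves Theorem~\ref{thm:interp}.

\section{Further questions}

The constants produced by our argument are very small, mostly because of the auxiliary curve $Y_0$.

\begin{question}
What is the least number of points in a rationally trivial zero-cycle on $X\times Y$ which is not fibral? Is it asymptotic to a constant multiple of $gh$, and is it attained by a principal divisor on a single curve?
\end{question}

Lemmas~\ref{lem:rows} and \ref{lem:columns} rely on the fact that $T$ is a union of rational curves. With three or more factors $T$ would have higher dimension, and it would contain curves of large gonality.

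\begin{problem}
Prove an analogue of Theorem~\ref{thm:interp} for a product of $m$ general curves, in a range proportional to the product of all the genera.
\end{problem}

Our proof also varies the two factors independently, so it says nothing about self-products.

\begin{question}
Let $X$ be very general of genus $g$. Is every rationally trivial zero-cycle on $X\times X$ with at most $cg^2$ points a sum of principal divisors on rows, columns, and curves of genus $O(g^2)$?
\end{question}

\end{document}
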